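\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\vt}{\vartheta}
\newcommand{\ls}{\lesssim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Hermite spectral projection]{Sharp $L^p$--$L^q$ bounds for\\ the Hermite spectral projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

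\begin{abstract}
We determine the exact order of the $L^p$--$L^q$ norm of the Hermite spectral projection $\Pi_\lambda$ on $\R^d$, logarithmic factors included, for all $d\ge2$ and $1\le p\le 2\le q\le\infty$. In particular, we find all such $p,q$ for which $\Pi_\lambda$ is uniformly bounded. We also show that the uniform resolvent estimate for the Hermite operator and the critical Carleman inequality for the heat operator hold precisely in the Kenig--Ruiz--Sogge range. The main tool is a decomposition near the caustic by the spectral calculus of the generator of dilations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cH=-\Delta+|x|^2$ be the Hermite operator on $\R^d$, $d\ge2$. Its eigenvalues are the numbers $\lambda\in2\N_0+d$, and $\Pi_\lambda$ denotes the orthogonal projection onto the corresponding eigenspace. We study the operator norm
\[
\|\Pi_\lambda\|_{p\to q},\qquad 1\le p\le2\le q\le\infty .
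\]
These norms enter the summability theory of Hermite expansions \cite{K} and unique continuation for parabolic equations \cite{E,EV,JLR3}.

Put $\delta(p,q)=1/p-1/q$. For $p=2$ the answer is known:
\begin{equation}\label{known}
\|\Pi_\lambda\|_{2\to q}\sim\max\big(\lambda^{\frac d2\delta(2,q)-\frac12},\ \lambda^{\frac d6\delta(2,q)-\frac16},\ \lambda^{-\frac12\delta(2,q)}\big).
\end{equation}
Karadzhov \cite{K} and Koch--Tataru \cite{KT} proved this for $q\ne q_\circ:=2(d+3)/(d+1)$. The case $q=q_\circ$ is due to Jeong, Lee and Ryu \cite{JLR1} when $d\ge3$. When $d=2$ it was obtained recently by Xie and Zhang \cite{XZ} and, independently, by Jeong, Lee and Ryu (see the account in \cite{XZ}).

For general $p,q$, neither factorization through $L^2$ nor interpolation recovers the right order from \eqref{known}. The general problem was taken up in \cite{JLR2}. There the sharp bounds were found for the restriction of $\Pi_\lambda$ to the ball $|x|<\sqrt\lambda/2$, and partial results were obtained near the sphere $|x|=\sqrt\lambda$ and on the whole space. We solve the problem on the whole space.

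By duality the norm depends only on
\[
a=\min(1/p',1/q),\qquad b=\max(1/p',1/q).
\]
In the $(a,b)$-plane consider the points
\begin{gather*}
\fD=\Big(0,\frac{d-1}{2d}\Big),\qquad \fV_1=\Big(\frac{d-3}{2d},\frac{d-1}{2d}\Big),\\
\fV_2=\Big(\frac{(d^2-2d-1)_+}{2d(d+1)},\frac d{2(d+1)}\Big),\qquad
\fV_3=\Big(\frac{d^2+d+2}{2(d+1)(d+3)},\frac d{2(d+1)}\Big).
\end{gather*}
Let $\Sigma$ be the union of the closed segments $[\fD,\fV_1]$ and $[\fV_2,\fV_3]$ if $d\ge3$, and let $\Sigma=[\fV_2,\fV_3]$ if $d=2$. With $\delta=\delta(p,q)=1-a-b$, set
\[
\mathrm B_{p,q}(\lambda)=\max\big(\lambda^{\frac d6\delta-\frac13},\ \lambda^{\frac d2\delta-1},\ \lambda^{\frac d6(b-a)+\frac{b-1}3},\ \lambda^{\frac d2(b-a)-\frac12},\ \lambda^{-\frac\delta2}\big).
\]

\begin{thm}\label{main}
Let $d\ge2$ and $1\le p\le2\le q\le\infty$. Then
\[
\|\Pi_\lambda\|_{p\to q}\sim
\begin{cases}
\mathrm B_{p,q}(\lambda),&(a,b)\notin\Sigma,\\
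\mathrm B_{p,q}(\lambda)\,(\log\lambda)^{b},&(a,b)\in\Sigma.
\end{cases}
\]
On $\Sigma$ the restricted weak type bound holds without the logarithm.
\end{thm}

We use \eqref{known} only for $q\neq q_\circ$. So the argument also gives a new proof of the endpoint case, for all $d\ge2$ at once.

\subsubsection*{Uniform estimates}
For $d\ge3$, uniform boundedness of $\Pi_\lambda$ was proved on a certain pentagon in \cite[Theorem 1.6]{JLR2}. The gap between that pentagon and the necessary conditions was left open. Theorem \ref{main} closes it.

\begin{cor}\label{unif}
Let $d\ge3$ and $1\le p\le2\le q\le\infty$. Then $\sup_\lambda\|\Pi_\lambda\|_{p\to q}<\infty$ if and only if $\delta(p,q)\le2/d$, $|1/p+1/q-1|\le1/d$, and $(a,b)\ne\fV_1$.
\end{cor}

The same method applies to the resolvent, and hence to the Carleman inequality of Escauriaza \cite{E}.

\begin{thm}\label{resolvent}
Let $d\ge3$, $1\le p,q\le\infty$, $\delta(p,q)=2/d$, $1<r<\infty$, and $0<c\le1/2$. The following are equivalent.

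\noindent{\rm(i)} $\frac{2d}{d+3}<p<\frac{2d}{d+1}$.

\noindent{\rm(ii)} $\|(\cH-z)^{-1}\|_{p\to q}\le C$ for all $z\in\mathbb C$ with $\dist(z,2\N_0+d)\ge c$.

\noindent{\rm(iii)} For all $\alpha\in\R$ with $\dist(2\alpha-\frac dq-\frac2r,\N_0)\ge c$ and all $g\in C_c^\infty(\R^{d+1}\setminus\{0\})$,
\[
\big\|t^{-\alpha}e^{-\frac{|x|^2}{8t}}g\big\|_{L^r_t(\R_+;L^q_x)}\le C\big\|t^{-\alpha}e^{-\frac{|x|^2}{8t}}(\partial_t+\Delta)g\big\|_{L^r_t(\R_+;L^p_x)}.
\]
\end{thm}

The range (i) is that of the uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS}. Previously (ii) and (iii) were known for $p=2d/(d+2)$ \cite{EV} and for $\frac{2d(d-1)}{d^2+2d-4}<p<\frac{2(d-1)}d$ \cite{JLR3}.

\subsubsection*{Localized estimate}
Introduce the affine functions
\begin{align*}
\kappa_1&=d-2-d(a+b),&\kappa_2&=(d+1)b-\tfrac d2,\\
\kappa_3&=2db-da-\tfrac{d+1}2,&\kappa_4&=\tfrac{d+3}2(a+b)-\tfrac{d+1}2,
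\end{align*}
and put $\kappa=\max(0,\kappa_1,\dots,\kappa_4)$. Then $\mathrm B_{p,q}(\lambda)=\lambda^{\frac d6\delta-\frac13+\frac\kappa3}$. Let $\chi_{\lambda,\mu}$ be the indicator function of $\{\mu/2\le1-|x|/\sqrt\lambda\le\mu\}$, and let $\fC=\big(\frac{(d-1)^2}{2d(d+1)},\frac{d-1}{2d}\big)$.

\begin{thm}\label{annulus}
Let $d\ge2$, $\lambda^{-2/3}\le\mu\le1/4$, and $1\le p\le2\le q\le\infty$. If $(a,b)\notin[\fD,\fC]$, then
\[
\|\chi_{\lambda,\mu}\Pi_\lambda\chi_{\lambda,\mu}\|_{p\to q}\ls\lambda^{\frac d6\delta-\frac13}(\lambda^{\frac13}\mu^{\frac12})^{\max(\kappa_1,\kappa_3,\kappa_4)} .
\]
On $[\fD,\fC]$ the same bound holds in the restricted weak type sense.
\end{thm}

This proves \cite[Conjecture 1.3]{JLR2} off the segment $[\fD,\fC]$. On that segment the strong type bound fails already for the ball $|x|<\sqrt\lambda/2$ \cite[Theorem 1.2]{JLR2}.

\subsubsection*{Decomposition near the caustic}
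Following \cite{JLR1}, we write the kernel of $\Pi_\lambda$ as a time integral with Mehler's phase $\phi$. The difficulty lies at the caustic, where two critical points of $\phi$ merge. In \cite{JLR1} the integral is cut according to the distance from the zero of $\phi''$, and the pieces are estimated as oscillatory integral operators.

We keep this geometric idea, but we replace the cutoffs by operators. After conjugation with a free Schr\"odinger propagator, $\phi''$ is a multiple of the symbol of the generator of dilations $A$, so we cut with functions of $A$. The kernels of the pieces remain explicit, and their $L^2$ bounds follow from an exact identity. This is enough at $\fV_3$. At $\fV_1$ and $\fV_2$ one must also control rays which graze the caustic. For these we use a refinement of Karadzhov's estimate for functions with large angular momentum and small radial derivative.

\smallskip
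\noindent{\it Organization.} Section 2 derives the upper bounds from an estimate near the caustic, Proposition \ref{caustic}. Section 3 reduces that proposition to $L^2$ estimates, which are proved in Section 4. Section 5 contains the lower bounds.

\smallskip
\noindent{\it Notation.} Implicit constants may depend on $d$, on the exponents, on orders of differentiation, and on $N$, which stands for an arbitrarily large number. $K(x,y)$ is the kernel of an operator $K$. The Fourier transform is unitary, and $L=-\Delta$.

\section{The projection operator $\Pi_\lambda$}

\subsection{Rescaling}
Let $\lambda\ge1$ be real, not necessarily an eigenvalue. Put
\[
R=\lambda^{1/3},\qquad V(x)=R^2-R^{-2}|x|^2,\qquad H=L-V .
\]
The dilation $x\mapsto R^{1/2}x$ transforms $(\cH-\lambda)/R$ into $H$. The eigenvalues $E$ of $H$ are spaced $2/R$ apart, and we denote the eigenprojections by $P_E$. Set
\[
U_t=e^{-itH/2},\qquad\cP[\eta]=\int\eta(t)U_t\,dt .
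\]

A \emph{$\rho$-bump} is a smooth function $\eta$ supported in $\{|t|\le2\min(\rho,R)\}$ with $|\eta^{(k)}|\ls\rho^{-k}$ for all $k$. It is a \emph{$\rho$-piece} if it also vanishes for $|t|\le\rho/2$. Since $U_{-t}(x,y)=\overline{U_t(x,y)}$, we may assume that pieces are supported in $t>0$ when we estimate them.

If $\lambda$ is an eigenvalue, let $\cP=\int_{-\pi R}^{\pi R}U_t\,dt=2\pi RP_0$. In this case $U_{\pi R}=\pm J$, where $Jf(x)=f(-x)$. Choose an $R$-bump $\eta$ whose translates by $\pi R\mathbb Z$ sum to $1$. Then
\begin{equation}\label{scaling}
\cP=(1\pm J)\cP[\eta],\qquad \|\Pi_\lambda\|_{p\to q}=(2\pi)^{-1}\lambda^{\frac d6\delta(p,q)-\frac13}\|\cP\|_{p\to q}.
\end{equation}
So the bound we seek for $\cP$ is $R^\kappa$.

The letters $T,\tau,s$ denote dyadic numbers in $[1,R]$. Let $\chi_1$ be the indicator function of $\{V<4\}$. For $T\ge2$ let $\chi_T$ be that of $\{T^2\le V<4T^2\}$. Put $\chi_{\le T}=\sum_{\tau\le T}\chi_\tau$ and $\chi_{<T}=\chi_{\le T}-\chi_T$. With $\chi_{1/2}=0$, put also
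\[
\tilde\chi_T=\chi_T+\chi_{T/2},\qquad \langle K\rangle_T=\chi_TK\chi_{\le T}+\chi_{<T}K\chi_T .
\]
Thus $K=\sum_T\langle K\rangle_T$. Note that $V_+$ is Lipschitz with constant $2$.

\subsection{Interpolation}
For $X=(a,b)\in[0,\frac12]^2$, let $\|K\|_X$ be the norm of $K$ from $L^{1/(1-a)}$ to $L^{1/b}$. Let $\|K\|_X^*$ be the restricted weak type norm, that is, the best constant in
\[
|\langle Kf,g\rangle|\le C|F|^{1-a}|G|^{1-b},\qquad|f|\le\chi_F,\quad |g|\le\chi_G .
\]
Both are log-convex in $X$. We call a segment \emph{admissible} if it is parallel to neither axis, or if it lies in $\{a=0\}$. For $X=(1-\theta)X_0+\theta X_1$, $0<\theta<1$, we use two standard facts.

\smallskip
(M) (Marcinkiewicz, \cite[Ch.~V]{SW}.) If $[X_0,X_1]$ is admissible, then $\|K\|_X\ls(\|K\|^*_{X_0})^{1-\theta}(\|K\|^*_{X_1})^\theta$.

(B) (Bourgain \cite{B}.) Suppose $\|K_n\|^*_{X_i}\le M_in^{e_i}$ for dyadic $n$, where $e_0e_1<0$ and $(1-\theta)e_0+\theta e_1=0$. Then $\|\sum_nK_n\|_X^*\ls M_0^{1-\theta}M_1^\theta$. If $a_0=a_1$ and the hypothesis holds for the norms $\|\cdot\|_{X_i}$, the same bound holds from $L^{1/(1-a)}$ to $L^{1/b,\infty}$.
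\smallskip

We shall also need the points
\[
\fA=\Big(\frac{d-1}{2(d+1)},\frac12\Big),\qquad\fE=\Big(\frac{d-2}{2d},\frac12\Big),\qquad\fG=\Big(\frac1{q_\circ},\frac12\Big).
\]

\subsection{Quasimodes}
Mehler's formula gives, for $h>0$,
\[
e^{-hH}(x,x)=(2\pi R\sinh\tfrac{2h}R)^{-\frac d2}e^{hR^2-R^{-1}|x|^2\tanh\frac hR}\ls h^{-\frac d2}e^{h^3/3+hV_+(x)}.
\]
Taking $h=1/M$ and interpolating with the trivial $L^2$ bound, we get
\begin{equation}\label{heat}
\|\chi_{\le T}1_{(-\infty,M]}(H)\|_{2\to1/a}\ls M^{\frac d2(\frac12-a)},\qquad M\gtrsim T^2,\quad0\le a\le\tfrac12 .
\end{equation}

We recall the localized estimate of Koch and Tataru (\cite[Theorem 3]{KT}; see also \cite[Sections 1 and 2]{JLR1}). If $\chi$ is the indicator function of the set where $(1-|x|^2/\lambda)_++\lambda^{-2/3}\sim\mu$, then
\begin{equation}\label{kt}
\|\chi\Pi_\lambda\|_{2\to q}\ls
\begin{cases}
\lambda^{-\frac12\delta(2,q)}\mu^{\frac14-\frac{d+3}4\delta(2,q)},&2\le q\le\frac{2(d+1)}{d-1},\\
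(\lambda\mu)^{\frac d2\delta(2,q)-\frac12},&\frac{2(d+1)}{d-1}\le q\le\infty.
\end{cases}
\end{equation}
Put $q_*=2d/(d-2)$ and, for Schwartz functions $u$,
\[
[u]_\rho=\rho^{-1/2}\|u\|_2+\rho^{1/2}\|Hu\|_2 .
\]

\begin{lem}\label{quasi}
Let $0<\rho\ls R$. If $d\ge3$, then $\|u\|_{q_*}\ls[u]_\rho$. If $d\geq 2$ and $\rho\gtrsim\tau^{-2}$, then
\[
\|\chi_\tau u\|_{1/a}\ls\tau^{\frac{d+3}2a-\frac{d+1}4}[u]_\rho,\qquad\tfrac{d-1}{2(d+1)}\le a\le\tfrac12 .
\]
\end{lem}

\begin{proof}
Since $\sum_E(1+\rho|E|)^{-2}\ls R/\rho$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\textstyle\sum_E\|P_Eu\|_2\ls R^{1/2}[u]_\rho .
\end{equation}
By \eqref{known} and scaling, $\|P_E\|_{2\to q_*}\ls R^{-1/2}$ for every $E$. This proves the first claim.

For $|E|\le\tau^2/2$, apply \eqref{kt} to the eigenvalue $\lambda+RE\sim\lambda$. It gives $\|\chi_\tau P_E\|_{2\to1/a}\ls R^{-1/2}\tau^{\frac{d+3}2a-\frac{d+1}4}$, and we use \eqref{cs} again. By \eqref{heat} and a dyadic decomposition in $|E|$, the remaining eigenvalues contribute at most
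\[
C\tau^{d(\frac12-a)-2}\|Hu\|_2\ls\tau^{d(\frac12-a)-1}[u]_\rho .
\]
This is acceptable because $a\ge\frac{d-1}{2(d+1)}$.
\end{proof}

Since $\cP[\eta]H=-2i\cP[\eta']$, every $\rho$-bump satisfies
\begin{equation}\label{bumpmode}
[\cP[\eta]^*g]_\rho\ls\rho^{1/2}\|g\|_2 .
\end{equation}

\subsection{The phase function}
Let $0<t\le2R$ and $\vt=t/R$. By Mehler's formula, $U_t(x,y)=(2\pi iR\sin\vt)^{-d/2}e^{i\phi}$, where
\[
\phi=\frac{R^2t}2+\frac{|x-y|^2}{4R}\cot\frac\vt2-\frac{|x+y|^2}{4R}\tan\frac\vt2 .
\]
Primes denote derivatives in $t$. Set
\begin{gather*}
w_1=\frac{|x-y|}{2R}\cot\frac\vt2\sim\frac{|x-y|}t,\qquad w_2=\frac{|x+y|}{2R}\tan\frac\vt2\sim\frac{t|x+y|}{R^2},\\
\cD(x,y)=R^2-\frac{(|x-y|+|x+y|)^2}{4R^2}.
\end{gather*}
Then $\cD\le V(y)$, and the caustic is the set $\{\cD=0\}$. We have $w_1'=-w_1/(R\sin\vt)$, $w_2'=w_2/(R\sin\vt)$, $|w_i^{(k)}|\ls w_it^{-k}$, and
\begin{gather}
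2\phi'=\tfrac12(V(x)+V(y))-w_1^2-w_2^2=\cD-(w_1-w_2)^2=V(x)-|\nabla_x\phi|^2,\label{ph1}\\
\phi''=(w_1^2-w_2^2)/(R\sin\vt).\label{ph2}
\end{gather}

We use integration by parts in the following form. Suppose $\alpha$ is supported in an interval of length $O(l)$, on which $|\alpha^{(k)}|\ls l^{-k}$, $|\phi'|\gtrsim M$ and $|\phi^{(k+2)}|\ls Ml^{-k-1}$ for $k\ge0$. Then
\begin{equation}\label{ibp}
\Big|\int e^{i\phi}\alpha\,dt\Big|\ls l(1+lM)^{-N}.
\end{equation}

\begin{lem}\label{easy}
There are constants $C_0\gg1$ and $0<c_0\ll C_0^{-1}$ with the following property. Let $\eta$ be a $\rho$-piece, and let $V(x),V(y)<4T^2$.

\noindent{\rm(i)} If $\rho\ge C_0T$ or $|x-y|\ge C_0\rho T$, then
\[
|\cP[\eta](x,y)|\ls\rho^{1-\frac d2}(1+\rho T^2+|x-y|^2/\rho)^{-N}.
\]
{\rm(ii)} If $T^{-2}\le\rho\le c_0T$ and $V(x),V(y)\ge T^2/4$, then
\[
|\cP[\eta](x,y)|\ls\rho^{1-\frac d2}(\rho T^2)^{-\frac12}\big(1+|x-y|/(\rho T)\big)^{-N}.
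\]
\end{lem}

\begin{proof}
Each $w_i$ varies by a bounded factor on $\supp\eta$.

In (i) we have $w_1+w_2\gtrsim C_0T$. This is clear if $|x-y|\ge C_0\rho T$. If $\rho\ge C_0T$ and $\eta\ne0$, then $T\le4R/C_0$, so $|x|\ge R^2/2$. Hence $w_1+w_2\gtrsim\rho(|x-y|+|x+y|)/R^2\gtrsim\rho$. By \eqref{ph1},
\[
|\phi'|\gtrsim w_1^2+w_2^2\gtrsim T^2+|x-y|^2/\rho^2,
\]
and \eqref{ibp} applies.

In (ii) we have $w_2\ls c_0T$. If $w_1\le T/4$ on $\supp\eta$, then $\phi'\gtrsim T^2$ and we use \eqref{ibp}. Otherwise $\phi''\gtrsim T^2/\rho$ by \eqref{ph2}, and we use van der Corput's lemma. The decay in $|x-y|$ comes from (i).
\end{proof}

\begin{lem}\label{interior}
Let $\eta$ be a $\rho$-piece with $T^{-2}\le\rho\le c_0T$. For $0\le a\le b\le\frac12$,
\[
\|\tilde\chi_T\cP[\eta]\tilde\chi_T\|_X\ls T^{\kappa_1}(\rho T^2)^{e},\qquad e=\max\big(db,\tfrac{d+1}2(a+b)\big)-\tfrac{d-1}2 .
\]
\end{lem}

\begin{proof}
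The function $e$ is affine on either side of the segment $[(0,0),\fA]$, so it suffices to check four points. At $(0,0)$ and $(0,\frac12)$ use Lemma \ref{easy}(ii). At $(\frac12,\frac12)$ the norm is $O(\rho)$. At $\fA$ it is $O(\rho^{1/2}T^{-1/(d+1)})$ by \eqref{bumpmode}, Lemma \ref{quasi} and duality.
\end{proof}

Note that $\kappa_1+3e=\max(\kappa_3,\kappa_4)$. The remaining times, $\rho\sim T$, are those at which the caustic occurs.

\begin{prop}\label{caustic}
Let $\eta$ be a $\rho$-piece with $\rho\sim T$, and let $K=\cP[\eta]$.

\noindent{\rm(i)} $\|\langle K\rangle_T\|_X^*\ls T^{\kappa_2}$ for $X\in[(\frac14,\frac14),\fG]$.

\noindent{\rm(ii)} $\|\langle K\rangle_T\|_X^*\ls T^{\max(\kappa_2,\kappa_3)}$ for $X$ near $\fD$, $\fV_1$ or $\fV_2$ if $d\ge3$, and for $X=(0,b)$ near $\fV_2$ if $d=2$.

\noindent{\rm(iii)} $\|\tilde\chi_TK\tilde\chi_T\|_X^*\ls T^{\kappa_3}$ for $X=\fC,\fD$.
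\end{prop}

We assume this proposition for the rest of the section.

\subsection{Summation}
Let $\eta$ be an $R$-bump. For each $T$, a dyadic partition of unity gives $\eta=\eta^T+\sum_{\rho>T^{-2}}\eta_\rho$, where $\eta^T$ is a $T^{-2}$-bump and $\eta_\rho$ is a $\rho$-piece. Accordingly,
\begin{equation}\label{four}
\langle\cP[\eta]\rangle_T=\mathcal C_T+\mathcal I_T+\mathcal F_T+\mathcal N_T.
\end{equation}
Here, with the sums taken over dyadic $\rho>T^{-2}$,
\[
\mathcal C_T=\langle\cP[\eta^T]\rangle_T,\quad
\mathcal I_T=\sum_{\rho\le c_0T}\tilde\chi_T\langle\cP[\eta_\rho]\rangle_T\tilde\chi_T,\quad
\mathcal F_T=\sum_{c_0T<\rho<C_0T}\langle\cP[\eta_\rho]\rangle_T,
\]
and $\mathcal N_T$ is the remainder. We claim that for every $X$,
\begin{equation}\label{CN}
\|\mathcal C_T\|_X+\|\mathcal N_T\|_X\ls T^{\kappa_1}.
\end{equation}
Indeed, $\cP[\eta^T]$ is a function of $H$ bounded by $CT^{-2}(1+|H|/T^2)^{-N}$, so the first bound follows from \eqref{heat}. In each term of $\mathcal N_T$, either $\rho\ge C_0T$, or $\rho\le c_0T$ and $|x-y|\ge 3T^2/8$. By Lemma \ref{easy}(i) and Young's inequality, such a term has norm $O(\rho^{-\kappa_1/2}(\rho T^2)^{-N})$. These bounds sum to $O(T^{\kappa_1})$.

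\begin{lem}\label{sum}
Let $\mathcal B_T=\langle\mathcal B_T\rangle_T$. Suppose $\|\mathcal B_T\|^*\ls T^h$ on an admissible segment, on which $h$ is affine and nonconstant. Let $X=(a,b)$ be an interior point of the segment with $a\le b$ and $h(X)\ge0$. Then
\[
\textstyle\|\sum_T\mathcal B_T\|_X^*\ls R^{h(X)},\qquad\|\sum_T\mathcal B_T\|_X\ls R^{h(X)}(\log2R)^b .
\]
\end{lem}

\begin{proof}
The first bound is a geometric sum if $h(X)>0$, and follows from (B) if $h(X)=0$. By (M), $\|\mathcal B_T\|_X\ls R^{h(X)}$. The $O(\log2R)$ functions $\chi_T$ have disjoint supports. So we lose a factor $(\log2R)^b$ in summing $\chi_T\mathcal B_T$, and a factor $(\log2R)^a$ in summing $\chi_{<T}\mathcal B_T\chi_T$.
\end{proof}

\begin{prop}\label{vertices}
Let $X\in\{\fV_2,\fV_3\}$, or let $d\ge3$ and $X\in\{\fD,\fV_1\}$. For an $R$-bump $\eta$,
\[
\|\cP[\eta]\|^*_X\ls R^{\kappa},\qquad\|\cP[\eta]\|_X\ls R^{\kappa}(\log2R)^b .
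\]
\end{prop}

\begin{proof}
First let $X=\fV_2$ or $\fV_3$, so that $\kappa=\kappa_2=0$ at $X$. Take a short segment centered at $X$, as follows. For $\fV_3$ it lies on the line $\kappa_2=\kappa_4$, which passes through $(\frac14,\frac14)$ and $\fG$. For $\fV_2$ it lies on the line $\kappa_2=\kappa_3$ if $d\ge3$, and on $\{a=0\}$ if $d=2$.

The segment is admissible, and on it $e>0$ and $\kappa_1,\kappa_3,\kappa_4\le\kappa_2$. By \eqref{CN}, Lemma \ref{interior} and Proposition \ref{caustic}, all four terms of \eqref{four} satisfy $\|\cdot\|^*\ls T^{\kappa_2}$ there. Now apply Lemma \ref{sum}.

Next let $X=\fD$ or $\fV_1$, so that $\kappa=\kappa_1=\kappa_3\ge0>\kappa_2$ at $X$. Lemma \ref{sum} applies to $\mathcal C_T+\mathcal N_T$ with $h=\kappa_1$, and to $\mathcal F_T$ with $h=\kappa_3$.

Near $X$ we have $e=db-\frac{d-1}2$, which vanishes at $X$. With $(1/p',1/q)=X$, Lemma \ref{interior} and (B) give
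\[
\|\mathcal I_Tf\|_{q,\infty}\ls T^{\kappa_1}\|f\|_p .
\]
The $L^2$ and $L^\infty$ norms of $\mathcal I_Tf$ are $O(R^C\|f\|_p)$. Hence only $O(\log 2R)$ dyadic level sets matter, and $\|\mathcal I_Tf\|_q\ls T^{\kappa_1}(\log2R)^{1/q}\|f\|_p$. Finally, $\mathcal I_T=\tilde\chi_T\mathcal I_T\tilde\chi_T$, the $\tilde\chi_T$ have bounded overlap, and $p\le q$. So each of the two norms of $\sum_T\mathcal I_T$ is bounded by a constant times its supremum over $T$.
\end{proof}

\subsection{Proofs of the upper bounds}

\begin{proof}[Proof of Theorem \ref{main}, upper bounds]
Let $X'$ be the reflection of $X$ in the diagonal, and extend $\kappa$ symmetrically. The point $(1/q_\circ,1/q_\circ)$ is the midpoint of $[\fV_3,\fV_3']$. By Proposition \ref{vertices}, duality and (M), we get $\|\cP\|_{q_\circ'\to q_\circ}\ls1$. Since $\cP^*\cP=2\pi R\cP$, this gives \eqref{known} for $q=q_\circ$. Thus $\|\cP\|_X\ls R^\kappa$ on the edge $b=\frac12$, and by composition also at $(0,0)$.

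For $d\ge3$ the square $[0,\frac12]^2$ is tiled by the polygons
\begin{gather*}
[(0,0),\fD,\fV_1,\fV_1',\fD'],\qquad[\fV_1,\fV_2,\fV_3,\fV_3',\fV_2',\fV_1'],\qquad[\fV_2,\fE,\fG,\fV_3],\\
[\fD,(0,\tfrac12),\fE,\fV_2,\fV_1],\qquad[\fV_3,\fG,(\tfrac12,\tfrac12),\fG',\fV_3']
\end{gather*}
and their reflections. On these $\kappa$ equals $\kappa_1,0,\kappa_2,\kappa_3,\kappa_4$, respectively. For $d=2$ the first and fourth polygons are absent, and $\fV_1$ is replaced by $(0,0)$.

We have $\|\cP\|_X^*\ls R^\kappa$ at every vertex, and hence everywhere. Every $X\notin\Sigma$ with $a\le b$ and $0<b<\frac12$ is interior to an admissible segment on which $\kappa$ is affine. So (M) gives the strong bound there. On $\Sigma$ we interpolate the strong bounds of Proposition \ref{vertices}.
\end{proof}

The lower bounds are proved in Section 5. Corollary \ref{unif} follows by inspection. Indeed, $\mathrm B_{p,q}\le1$ exactly when $\delta\le2/d$ and $b-a\le1/d$, and the only point of $\Sigma$ at which $\mathrm B_{p,q}=1$ is $\fV_1$.

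\begin{proof}[Proof of Theorem \ref{annulus}]
After rescaling, the annulus lies in $\supp\tilde\chi_T$ for some $T\sim R\mu^{1/2}$. So we must bound $\tilde\chi_T\cP\tilde\chi_T$ by $T^{\max(\kappa_1,\kappa_3,\kappa_4)}$. The polygons on which this exponent is affine have the vertices $(0,0)$, $(0,\frac12)$, $\fA$, $(\frac12,\frac12)$, $\fC$, $\fD$ and their reflections.

At the first four vertices the strong bound follows from \eqref{kt}, and it extends to the edge $b=\frac12$ by interpolation. At $\fC$ and $\fD$, where $\kappa_1=\kappa_3$, we apply \eqref{four} for $T$ and $T/2$. The terms $\mathcal C,\mathcal N,\mathcal F$ are covered by \eqref{CN} and Proposition \ref{caustic}(iii). For $\mathcal I$ we use Lemma \ref{interior} and (B), along $[(0,0),\fA]$ and $\{a=0\}$ respectively. We conclude by log-convexity and (M), as above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
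(i)$\Rightarrow$(ii). By duality and (M), it suffices to bound $\|(\cH-z)^{-1}\|^*_{\fV_1}$. If $\operatorname{Re}z\le1$, Mehler's formula gives $|e^{-t(\cH-z)}(x,y)|\ls t^{-d/2}e^{-|x-y|^2/4t}$. The resolvent kernel is then $O(|x-y|^{2-d})$, and the weak type Hardy--Littlewood--Sobolev inequality applies.

Now let $\lambda=\operatorname{Re}z\ge1$. By conjugation we may assume $\operatorname{Im}z\ge0$. We have
\[
(\cH-z)^{-1}=\frac{i}{2(1-e^{i\pi(z-d)})}\int_0^{2\pi}e^{-it(\cH-z)/2}dt,
\]
and the prefactor is bounded. Split the integral smoothly into parts within distance $2$ of $0$, $\pi$ and $2\pi$. Use $e^{-i\pi\cH/2}=e^{-i\pi d/2}J$ and rescale. Since $\delta=2/d$, it remains to show $\|\cP[\eta]\|^*_{\fV_1}\ls1$ when $\supp\eta\subset[-2R,2R]$ and $|\eta^{(k)}(t)|\ls|t|^{-k}$ for $t\ne0$.

The $\eta_\rho$ are still $\rho$-pieces, so in the proof of Proposition \ref{vertices} only $\mathcal C_T$ needs a new argument. By Lemma \ref{easy}(i), the kernel of $\sum_T\mathcal C_T$ is bounded by
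\[
C\sum_\rho\rho^{1-\frac d2}(1+|x-y|^2/\rho)^{-N}\ls|x-y|^{2-d},
\]
which suffices.

(i)$\Rightarrow$(iii). As in \cite{E,EV}, put $\beta=2\alpha-\frac dq-\frac2r$, $t=e^{-4\sigma}$, and
\[
h(y,\sigma)=t^{-\beta/2}e^{-|y|^2/2}g(2\sqrt t\,y,t).
\]
Then $h$ is a Schwartz function, and (iii) becomes
\begin{equation}\label{carl}
\|h\|_{L^r_\sigma L^q_y}\ls\|(\partial_\sigma+\cH-d-2\beta)h\|_{L^r_\sigma L^p_y}.
\end{equation}
Let $M(\xi)=(\cH-d-2\beta+i\xi)^{-1}$. By (ii) and Cauchy's estimate, $M(\xi)$ and $\xi M'(\xi)$ are uniformly bounded from $L^p$ to $L^q$. Since $1<p\le2\le q<\infty$, bounded families of such operators are $\mathcal R$-bounded \cite[Proposition 1.13]{AB}. By Weis's theorem \cite{W}, $\mathcal R$-boundedness of $M(\xi)$ and $\xi M'(\xi)$ makes $M$ a Fourier multiplier from $L^rL^p$ to $L^rL^q$. This is \eqref{carl}.

Conversely, each of (ii) and (iii) gives a uniform resolvent bound on the lines $\operatorname{Re}z=\lambda\pm1$, $\lambda\in2\N_0+d$. For (iii), test \eqref{carl} on $h=\zeta(\epsilon\sigma)e^{i\xi\sigma}f(y)$ with $\zeta,f\in C_c^\infty$, and let $\epsilon\to0$. The three lines lemma, applied to $(\lambda-z)e^{(z-\lambda)^2}\langle(\cH-z)^{-1}f,g\rangle$, then yields $\|\Pi_\lambda\|_{p\to q}\ls1$. By \eqref{lowrad} below, this forces $\max(1/p',1/q)<\frac{d-1}{2d}$, which is (i).
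\end{proof}

\section{Estimates near the caustic: Proof of Proposition \ref{caustic}}

If $T\le2$, Lemma \ref{easy}(i) shows that the kernel of $\chi_{\le T}K\chi_{\le T}$ is $O((1+|x-y|)^{-N})$, and there is nothing to prove. So let $T\ge4$. We call $(x,y)$ a \emph{near pair} if $|x-y|\ls T^2$ and $|x|,|y|\ls R^2$. For near pairs, $w_1,w_2\ls T$ on $\supp\eta$.

\subsection{Decomposition by dilations}
Since $\cH$ commutes with the Fourier transform, Mehler's formula also holds in the frequency variables. It reads
\[
U_t=W_tF_tW_t,\qquad W_t=e^{i\mathrm c(t)L/2},\qquad\mathrm c(t)=R\cot\vt,
\]
where $F_t$ is the unitary operator given by
\[
\widehat{F_tf}(\xi)=e^{iR^2t/2}\Big(\frac R{2\pi i\sin\vt}\Big)^{\frac d2}\int e^{-iR\xi\cdot\xi'/\sin\vt}\hat f(\xi')\,d\xi'.
\]

Let $A=-i(x\cdot\nabla+d/2)$, so that $e^{ivA}f(x)=e^{dv/2}f(e^vx)$. For $s\le T$ put $S=R^2s$. Given $\gamma\in C_c^\infty(-1,1)$, define
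\begin{equation}\label{defK}
\psi(z)=\int\gamma(\sigma)e^{i\sigma z/S}d\sigma,\qquad\cK[\eta,\psi]=\int\eta(t)W_tF_t\psi(A)W_t\,dt .
\end{equation}
Fix $\gamma$ with $\int\gamma=1$ and with support in a small neighborhood of $0$, and let $K^s=\cK[\eta,\psi]$. For $\tau\le T$ we decompose
\[
K=\sum_{s\le\tau}K_{\tau,s},\qquad K_{\tau,s}=
\begin{cases}K^s-K^{s/2},&s<\tau,\\K-K^{\tau/2},&s=\tau,\end{cases}
\]
where $K^{1/2}=0$.

\subsection{The kernel of $K_{\tau,s}$}

\begin{lem}\label{kernel}
We have $|K_{\tau,s}(x,y)|\ls1$ for all $x,y$. If $(x,y)$ is a near pair and $V(y)_+\ls\tau^2$, then
\[
|K_{\tau,s}(x,y)|\ls T^{-\frac d2}s^{-\frac12}(1+s^{-2}|\cD(x,y)|)^{-N}.
\]
\end{lem}

\begin{proof}
Let $r=e^{\sigma/S}$ and $z_\pm=(r-1)/(1\pm\cos\vt)$. Then $z_\pm=O(|\sigma|s^{-1}T^{-2})$, so $|z_\pm|\le1/2$ by the choice of $\gamma$. In the frequency variables, the kernel of $W_tF_te^{i\sigma A/S}W_t$ has amplitude proportional to $r^{d/2}$ and phase
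\[
\frac R{4\sin\vt}\big((r+\cos\vt)|\xi-\xi'|^2-(r-\cos\vt)|\xi+\xi'|^2\big).
\]
We invert this Gaussian and compare with the case $r=1$. The kernel in $(x,y)$ is found to be
\[
U_t(x,y)\Big(\frac r{(1+z_+)(1+z_-)}\Big)^{\frac d2}\exp\Big(-i\frac{R(r-1)}{\sin\vt}\Big(\frac{w_1^2}{1+z_-}-\frac{w_2^2}{1+z_+}\Big)\Big).
\]
This proves the first claim.

For a near pair, each of the two terms in the exponent is $O(T/s)$. Replacing $r-1$ by $\sigma/S$ and $z_\pm$ by $0$ causes a relative error $O(s^{-1}T^{-2})$. By \eqref{ph2}, we therefore have $K^s(x,y)=\int\eta\,\alpha^s\,U_t(x,y)\,dt$, where
\[
\alpha^s(t)=\int\gamma(\sigma)e^{-i\sigma\phi''/s}(1+\mathcal E(\sigma,t))\,d\sigma,\qquad|\partial_\sigma^j\partial_t^k\mathcal E|\ls s^{-1}T^{-k}.
\]
Since $|\phi^{(k+2)}|\ls T^{1-k}$, integration by parts in $\sigma$ and $\int\gamma=1$ give
\begin{equation}\label{amp}
|\partial_t^k\alpha^s|\ls s^{-k}(1+|\phi''|/s)^{-N},\qquad|\alpha^s-1|\ls(1+|\phi''|)/s .
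\end{equation}

If $|x|+|y|\le cR^2$ with $c$ small, then $w_1^2+w_2^2\ls cR^2$, so $\phi'\sim R^2\sim\cD$. In this case \eqref{ibp}, used on unit intervals, gives $O(R^{-N})$, which suffices.

Otherwise $w_1+w_2\sim T$. Then $w=w_1-w_2$ satisfies
\[
|w'|\sim1,\qquad|w^{(k)}|\ls T^{1-k},\qquad2\phi'=\cD-w^2,\qquad|\phi''|\sim|w| .
\]
Decompose the integral smoothly into parts where $1+|w|\sim n$, with $n$ dyadic and $1\le n\ls T$. Each part lives on at most two intervals of length $O(n)$. There, by \eqref{amp}, the amplitude $\alpha$ belonging to $K_{\tau,s}$ satisfies $|\alpha^{(k)}|\ls c_nn^{-k}$, where
\[
c_n=\min(n/s,(s/n)^N)\ \text{ if }s<\tau,\qquad c_n=\min(n/s,1)\ \text{ if }s=\tau .
\]

There are $O(1)$ values $n\gg1$ with $\cD\sim n^2$. For these, van der Corput's lemma gives $O(T^{-d/2}c_nn^{-1/2})$. This is acceptable, also for $s=\tau$, because then $n^2\sim\cD\le V(y)\ls s^2$.

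For the other $n$, either $n^2+|\cD|\ls1$ or $|\phi'|\gtrsim n^2+|\cD|$. By \eqref{ibp}, each contributes $O(T^{-d/2}ns^{-1}(n^2+|\cD|)^{-N})$, and we sum over $n$.
\end{proof}

\begin{lem}\label{Lq}
Let $|y|\ls R^2$ and $1+V(y)_+\sim\tau^2$. For $0\le b\le1$,
\[
\|K_{\tau,s}(\cdot,y)\|_{L^{1/b}(|x-y|\ls T^2)}\ls T^{\kappa_2}\tau^{(d-1)b-\frac12}(s/\tau)^{2b-\frac12}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{kernel}, it suffices to show that for $M\ge1$,
\[
|\{x:|x-y|\ls T^2,\ |\cD(x,y)|\le M\}|\ls T^{d+1}M(\tau^2+M)^{\frac{d-3}2}.
\]
Let $y=|y|e_1$ and $Z=(|x-y|+|x+y|)/2$. Write $x=(Z\omega_1,\sqrt{Z^2-|y|^2}\,\bar\omega)$ with $\omega=(\omega_1,\bar\omega)\in\mathbb S^{d-1}$. Then $|x\pm y|=Z\pm|y|\omega_1$, and
\[
dx=(Z^2-|y|^2)^{\frac{d-3}2}|x-y||x+y|\,dZ\,d\omega,\qquad Z^2-|y|^2=R^2(V(y)-\cD).
\]
Since $|y|(1-\omega_1)\le|x-y|\ls T^2$, the variable $\omega$ lies in a set of measure $O((T/R)^{d-1})$. (If $|y|\le R^2/2$, then $T\sim R$ and this is trivial.) Also $|x+y|\,dZ\le2Z\,dZ=R^2|d\cD|$. So the measure in question is at most $CT^{d+1}\int(V(y)-D)^{(d-3)/2}dD$, where $|D|\le M$ and $D<V(y)$. The claim follows.
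\end{proof}

\subsection{Frequency localization}
Fix real radial $\zeta,\zeta^+\in C_c^\infty(\{|\xi|<4\})$ such that $\zeta^+=1$ for $|\xi|\le3$, $\zeta=1$ for $\frac14\le|\xi|\le3$, and $\zeta=0$ for $|\xi|\le\frac18$. Put $Q=\zeta(D/T)$ and $Q^+=\zeta^+(D/T)$, where $D=-i\nabla$.

\begin{lem}\label{freq}
Let $(x,y)$ be a near pair with $V(x)<4T^2$. Then $((1-Q^+)K)(x,y)=O(T^{-N})$. If also $V(x)\ge T^2/4$, the same holds for $(1-Q)K$.
\end{lem}

\begin{proof}
The phase is quadratic in $x$. Hence $(QU_t)(x,y)=\alpha(t)U_t(x,y)$, where
\[
\alpha(t)=(2\pi)^{-\frac d2}\int\check\zeta(z)e^{-iz\cdot\nabla_x\phi/T}e^{i|z|^2\cot\vt/(2RT^2)}dz,\qquad|\alpha^{(k)}|\ls T^{-k}.
\]
Where $|2\phi'|\le T^2/8$, \eqref{ph1} shows that $\zeta=1$ near $\nabla_x\phi/T$. Since $\cot\vt/(RT^2)=O(T^{-3})$, Taylor expansion of the last exponential gives $\alpha=1+O(T^{-N})$ there. We separate this region by a smooth cutoff in $\phi'/T^2$, and apply \eqref{ibp} to the rest with $l=T$ and $M=T^2$. The proof for $Q^+$ is the same.
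\end{proof}

\subsection{Reduction to $L^2$ estimates}
The next lemma is proved in Section 4.

\begin{lem}\label{L2}
Let $s\le T$, and let $g$ be a Schwartz function with $\|g\|_2=1$.

\noindent{\rm(i)} $\|QK^s\|_{2\to2}\ls(Ts)^{1/2}$.

\noindent{\rm(ii)} $[Q(K^s)^*Q^+g]_{\sqrt{Ts}}\ls(Ts)^{1/4}$ and $[Q(K^s)^*Qg]_s\ls s^{1/2}$. For $s=T$ these bounds also hold with $K$ in place of $K^s$.

\noindent{\rm(iii)} If $d\ge3$ and $s<\tau\le T$, then $\|QK^s\chi_\tau\|_{\fE}\ls T^{1/2}(s/\tau)^{1/d}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{caustic}]
Tile $\R^d$ by cubes of side $T^2$. By Lemma \ref{easy}(i), the pairs of cubes at distance at least $CT^2$ contribute $O(T^{-N})$ in total. Since $p\le q$, it then suffices to estimate the operators restricted to one pair of cubes at distance $O(T^2)$. This restriction is understood from now on. One of the two cubes meets $\{V>0\}$, so only near pairs occur.

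The kernel $K(x,y)$ is symmetric and bounded. The convolution kernels of $Q$ and $Q^+$ have $L^1$ norm $O(1)$, and $L^1$ norm $O(T^{-N})$ outside the unit ball. So, by Lemma \ref{freq}, we may make the following replacements with errors $O(T^{-N})$:
\begin{align*}
\text{(0)}&\quad \chi_TK\chi_{\le T}\ \text{ by }\ \chi_TQK\chi_{\le T},&
\text{(1)}&\quad \chi_TK\chi_\tau\ \text{ by }\ \chi_TQK\chi_\tau,\\
\text{(2)}&\quad \chi_{<T}K\chi_T\ \text{ by }\ \chi_{<T}Q^+KQ\chi_T,&
\text{(3)}&\quad \tilde\chi_TK\tilde\chi_T\ \text{ by }\ \tilde\chi_TQKQ\tilde\chi_T .
\end{align*}
Put $\tau=T$ in the cases (0), (2) and (3). Let $M^j_s$ be the new operator in case $(j)$, with $K_{\tau,s}$ in place of $K$. Note that $\kappa_3-\kappa_2=(d-1)b-da-\frac12$. Lemma \ref{Lq} and the same properties of $Q$ and $Q^+$ give
\begin{equation}\label{axis}
\|M_s^j\|_{(0,b)}\ls T^{\kappa_2}\tau^{\kappa_3-\kappa_2}(s/\tau)^{2b-\frac12},\qquad j=1,2,3.
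\end{equation}

(i) Lemmas \ref{kernel} and \ref{L2}(i), together with $\|K\|_{2\to2}\ls T$, give
\[
\|M_s^0\|_{1\to\infty}\ls T^{-d/2}s^{-1/2},\qquad\|M_s^0\|_{2\to2}\ls(Ts)^{1/2}.
\]
By (B), we get the bound $T^{(1-d)/4}=T^{\kappa_2}$ for $\chi_TK\chi_{\le T}$ at $(\frac14,\frac14)$. By transposition it also holds for $\chi_{<T}K\chi_T$.

Next, \eqref{bumpmode} and Lemma \ref{quasi} give $\|K\chi_\tau\|_{(a,1/2)}\ls T^{1/2}\tau^{\frac{d+3}2(a-1/q_\circ)}$ for $a$ near $1/q_\circ$. So $\|K\chi_{\le T}\|^*_{\fG}\ls T^{1/2}=T^{\kappa_2}$ by (B). Log-convexity completes the proof of (i).

(ii) Let $d\ge3$ and $j=1,2$. By \eqref{bumpmode} and Lemma \ref{quasi}, $\|K\|_{\fE}\ls T^{1/2}$. Together with Lemmas \ref{L2}(ii), (iii) and \ref{quasi}, this gives
\[
\|M_s^j\|_{\fE}\ls T^{\frac12}(s/\tau)^{\frac1{2d}}.
\]
At $\fE$ we have $\kappa_2=\kappa_3=\frac12$. Interpolation with \eqref{axis} yields
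\[
\|M^j_s\|_X\ls T^{\kappa_2}\tau^{\kappa_3-\kappa_2}(s/\tau)^{\epsilon(X)},\qquad\epsilon(X)=2b-\frac12-\frac{d-1}{d-2}\,a,
\]
for $X$ in the triangle $[(0,0),(0,\frac12),\fE]$. This triangle is a neighborhood of $\fD,\fV_1,\fV_2$ in $[0,\frac12]^2$. Moreover,
\[
\epsilon(\fD)=\frac{d-2}{2d},\qquad\epsilon(\fV_1)=\frac1{2d(d-2)},\qquad\epsilon(\fV_2)=\frac{d-1}{2d(d+1)(d-2)}
\]
are positive. So we can sum in $s$ near these three points. The sum in $\tau$ is geometric if $\kappa_2\ne\kappa_3$. If $\kappa_2=\kappa_3$, which happens only near the interior point $\fV_2$, we use (B). For $d=2$ and $X=(0,b)$ near $(0,\frac13)$, both sums are geometric by \eqref{axis}.

(iii) Lemmas \ref{L2}(ii) and \ref{quasi} give $\|M^3_s\|_{\fA}\ls T^{-1/(d+1)}s^{1/2}$. With \eqref{axis} we obtain
\[
\|M_s^3\|_X\ls T^{\kappa_3}(s/T)^{2b-\frac12},\qquad X\in[(0,0),(0,\tfrac12),\fA].
\]
The points $\fC$ and $\fD$ are interior to two sides of this triangle. If $d\ge3$, they have $b>\frac14$, and we sum directly. If $d=2$, they have $b=\frac14$, and we use (B) along those sides.
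\end{proof}

\section{$L^2$ estimates: Proof of Lemma \ref{L2}}

In this section $\|\cdot\|$ is the $L^2$ norm. We let $\eta$ range over bounded families of $\rho$-pieces with $\rho\sim T$. We let $\psi$ range over the functions \eqref{defK}, with $\gamma$ in bounded subsets of $C_c^\infty(-1,1)$. Then $\|\psi\|_\infty\ls1$ and $\|\psi\|_1\ls S$ on $\R$. The class of such $\psi$ is stable under passing to
\begin{equation}\label{stable}
S^{-1}z\psi(z),\qquad\psi(z+2i),\qquad S(\psi(z)-\psi(z-2i)).
\end{equation}
The operators $\cK[\eta,\psi]$ and their adjoints preserve the Schwartz class and commute with rotations.

\subsection{An averaging identity}
The identity below is a form of the orthogonality relation for the affine group (cf.\ \cite{DM}).

\begin{lem}\label{avg}
Let $\mathbf n(f)=\min(T^{1/2}\|f\|,\ Ts^{1/2}\|L^{-1/2}f\|)$. Then
\[
|\langle\cK[\eta,\psi]f,g\rangle|\ls\mathbf n(f)\mathbf n(g).
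\]
\end{lem}

\begin{proof}
The Mellin transform $\mathcal Mf(z,\omega)=(2\pi)^{-1/2}\int_0^\infty\hat f(r\omega)r^{d/2+iz}dr/r$ is unitary onto $L^2(\R\times\mathbb S^{d-1})$, and it turns $A$ into multiplication by $z$. Plancherel's theorem in the variable $r^2/2$ gives
\[
\int_\R|\mathcal M(e^{i\mathrm cL/2}f)(z,\omega)|^2d\mathrm c=\int_0^\infty|\hat f(r\omega)|^2r^{d-3}dr
\]
for every $z$. Hence, for $h\in L^2\cap L^\infty(\R)$,
\[
\int_\R\|h(A)e^{i\mathrm cL/2}f\|^2d\mathrm c=\|h\|^2\|L^{-1/2}f\|^2 .
\]
Take $h(z)=|\psi(\pm z)|^{1/2}$, and note that $dt=\sin^2\vt\,|d\mathrm c|\sim(T/R)^2|d\mathrm c|$. Together with the trivial bound, this gives $\int|\eta|\,\|h(A)W_t^{\pm1}f\|^2dt\ls\mathbf n(f)^2$ for all choices of signs. Since $F_tA=-AF_t$,
\[
|\langle W_tF_t\psi(A)W_tf,g\rangle|\le\big\||\psi|^{1/2}(A)W_tf\big\|\,\big\||\psi|^{1/2}(-A)W_t^{-1}g\big\| .
\]
The Cauchy--Schwarz inequality in $t$ finishes the proof.
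\end{proof}

Since $\mathbf n(Qg)\ls s^{1/2}\|g\|$, this proves Lemma \ref{L2}(i).

\subsection{Commutation relations}
Let $\nu$ be the operator which multiplies spherical harmonics of degree $\ell$ by $\ell+\frac{d-2}2$. We use the same letter for its eigenvalues. Direct computation gives
\begin{gather*}
\psi(A)L=L\psi(A+2i),\qquad W_tA=(A+\mathrm cL)W_t,\\
LF_t=R^{-2}\sin^2\vt\,F_t|x|^2,\qquad|x|^2L=(A+i)^2+\nu^2 .
\end{gather*}
These imply
\begin{align}
L\cK[\eta,\psi]L&=R^{-2}\cK\big[\eta\sin^2\vt,\ ((z+i)^2+\nu^2)\psi(z+2i)\big],\label{R1}\\
\cK[\eta,\psi]A&=\cK[\eta,z\psi]+\cK[\mathrm c\eta,\psi]L,\label{R2}\\
\cK[\eta,\psi]H&=-2i\cK[\eta',\psi]-L\cK\big[\eta\csc^2\vt,\ \psi(z)-\psi(z-2i)\big].\label{R3}
\end{align}
The first two are immediate. For \eqref{R3}, write $W_tF_t\psi(A)W_t=W_t\psi(-A)W_t^{-1}U_t$. Then integrate by parts, using $U_tH=2i\partial_tU_t$ and
\[
\partial_t\big(W_t\psi(-A)W_t^{-1}\big)=-\tfrac i2\csc^2\vt\ LW_t\big(\psi(-A)-\psi(-A-2i)\big)W_t^{-1}.
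\]
By \eqref{stable}, we may read \eqref{R3} as
\begin{equation}\label{R4}
\cK H=T^{-1}\cK_1+(sT^2)^{-1}L\cK_2,
\end{equation}
where $\cK_1$ and $\cK_2$ are of the same type as $\cK=\cK[\eta,\psi]$.

\begin{proof}[Proof of Lemma \ref{L2}(ii)]
Let $g_1=Q^+g$ or $Qg$, and put $v=(K^s)^*g_1$. By Lemma \ref{avg}, $\|Qv\|\ls(Ts)^{1/2}$ in the first case, and $\|Qv\|\ls s$ in the second. So it suffices to show $\|HQv\|\ls1$.

By \eqref{R4}, the trivial bound $\|\cK_1\|_{2\to2}\ls T$, and Lemma \ref{avg},
\[
\|QHv\|\ls1+(sT^2)^{-1}s^{1/2}\,\mathbf n(Lg_1)\ls1 .
\]
The trivial bounds also give $\|v\|+\|Hv\|\ls T$. Hence
\[
R^{-2}\|xv\|^2\le\langle(H+R^2)v,v\rangle\ls R^2T^2 .
\]
Since $[H,Q]=R^{-2}[|x|^2,Q]$, it follows that
\[
\|[H,Q]v\|\ls R^{-2}(T^{-1}\|xv\|+T^{-2}\|v\|)\ls1 .
\]
For $v=K^*g_1$ we have $\|v\|\ls T$ and $\|Hv\|\ls1$, and the same argument applies.
\end{proof}

\subsection{A refinement of Karadzhov's estimate}

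\begin{lem}\label{refined}
Let $d\ge3$, $0<\rho\ls R$ and $\Lambda\ge1$. If the Schwartz function $u$ contains only spherical harmonics with $\nu\ge\Lambda$, then
\[
\|u\|_{q_*}\ls\Lambda^{-\frac1d}\,[u]_\rho^{1-\frac1d}\,[(A+i)u]_\rho^{\frac1d}.
\]
\end{lem}

\begin{proof}
Put $v(r,\omega)=r^{(d-2)/2}u(r\omega)$ and
\[
\|u\|_\sharp=\big\|\,\|v\|_{L^2(dr/r)}\big\|_{L^{q_*}(\mathbb S^{d-1})}.
\]
We have $\|u\|_{q_*}=\|v\|_{L^{q_*}(d\omega\,dr/r)}$ and $r\partial_rv=ir^{(d-2)/2}(A+i)u$. The one-dimensional Gagliardo--Nirenberg inequality in $\log r$ and H\"older's inequality in $\omega$ give
\[
\|u\|_{q_*}\ls\|u\|_\sharp^{1-1/d}\|(A+i)u\|_\sharp^{1/d}.
\]
By \eqref{cs}, it remains to show $\|u\|_\sharp\ls R^{-1/2}\Lambda^{-1/d}\|u\|$ when $Hu=Eu$.

In that case $v=\sum_\nu v_\nu(r)Y_\nu(\omega)$, where the $Y_\nu$ are spherical harmonics with $\sum\|Y_\nu\|^2=\|u\|^2$. Here $v_\nu(r)=(2/R)^{1/2}\mathcal L_n^\nu(r^2/R)$, where $\mathcal L^\nu_n$ is the normalized Laguerre function and $n$ depends on $\nu$ and $E$. The functions $v_\nu$ solve
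\[
(r\partial_r)^2v_\nu+r^2(V+E)v_\nu=\nu^2v_\nu .
\]
So for different $\nu$ they are orthogonal in $L^2(dr/r)$. The identity $L_n^\nu=\sum_{j\le n}L_j^{\nu-1}$ for Laguerre polynomials gives $\int_0^\infty\mathcal L_n^\nu(x)^2dx/x=1/\nu$. Thus $\int v_\nu^2\,dr/r=(R\nu)^{-1}$.

Sogge's bound \cite{S} states that $\|Y_\nu\|_{q_*}\ls\nu^{1/q_*}\|Y_\nu\|$. Therefore
\[
\|u\|_\sharp^2=\Big\|\sum_\nu\frac{|Y_\nu|^2}{R\nu}\Big\|_{q_*/2}\ls R^{-1}\sum_\nu\nu^{-\frac2d}\|Y_\nu\|^2 ,
\]
as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}(iii)]
Let $m\ge s$ be dyadic. Consider the Schwartz functions $g$ such that $\|g\|\ls1$, $\hat g$ is supported in $\{T/8\le|\xi|\le4T\}$, and $g$ contains only harmonics with $R^2m\le\nu<2R^2m$. When $m=s$ we drop the lower bound on $\nu$. Let $\fX_m$ be the class of sums of $O(1)$ functions $\cK[\eta,\psi]^*g$ with such $g$.

Recall that $\sin\vt\sim T/R$ and $|\mathrm c|\ls R^2/T$. Taking adjoints in \eqref{R4}, \eqref{R1} and \eqref{R2}, and using \eqref{stable}, we see that $u\in\fX_m$ implies
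\begin{equation}\label{closed}
sHu,\qquad m^{-2}Lu,\qquad m^{-2}Vu,\qquad\frac{(A+i)u}{R^2(s+m^2/T)}\quad\in\ \fX_m .
\end{equation}
For the second of these we write $L\cK^*g=(L\cK L)^*L^{-1}g$, and for the third we use $V=L-H$. We apply \eqref{closed} only a bounded number of times, so the implicit constants remain bounded.

Let $u\in\fX_m$. Lemma \ref{avg} and \eqref{closed} give
\[
\|u\|\ls(Ts)^{1/2},\qquad\|\nabla u\|\ls Ts,\qquad\|Hu\|\ls(T/s)^{1/2}.
\]
We claim that also $\|u\|\ls Ts/m$ when $m>s$.

If $m>R$, then $H\ge2\nu/R-R^2\ge m$ on the harmonics involved, and the claim follows from the bound on $Hu$. If $m\le R$, we use Hardy's inequality $L\ge\nu^2|x|^{-2}$ and the bound $R^4|x|^{-2}\ge2-R^{-4}|x|^2=1+R^{-2}V$. They give
\[
m^{-2}\|\nabla u\|^2\ge\|u\|^2+R^{-2}\langle Vu,u\rangle\ge\|u\|^2-R^{-2}\|Hu\|\|u\|\ge\|u\|^2-CTR^{-2}.
\]
This proves the claim.

Consequently $[u]_s\ls T^{1/2}(1+m^2/(Ts))^{-1/2}$ for all $u\in\fX_m$ and $m\geq s$. For $m>s$, Lemma \ref{refined} with $\Lambda=R^2m$ and \eqref{closed} now yield
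\[
\|u\|_{q_*}\ls T^{\frac12}\Big(\frac sm\Big)^{\frac1d}\Big(1+\frac{m^2}{Ts}\Big)^{\frac1d-\frac12}\le T^{\frac12}\Big(\frac sm\Big)^{\frac1d}.
\]
For $m=s$ the same bound holds by Lemma \ref{quasi}. It also applies to $m^{-2}Vu$. Since $\tau\ge2$, we have $V\sim\tau^2$ on $\supp\chi_\tau$, and therefore
\[
\|\chi_\tau u\|_{q_*}\ls T^{\frac12}(s/m)^{\frac1d}\min(1,m^2/\tau^2).
\]
If $\|g\|=1$, then $(K^s)^*Qg=\sum_{m\ge s}u_m$ with $u_m\in\fX_m$. Summing over $m$ gives $\|\chi_\tau(K^s)^*Qg\|_{q_*}\ls T^{1/2}(s/\tau)^{1/d}$. This is the dual form of (iii).
\end{proof}

\section{Lower bounds}

We now prove the lower bounds in Theorem \ref{main}. We may assume that $\lambda=2k+d$ is large. Write $x=(x_1,\bar x)$, and let $h_n$ be the normalized Hermite functions on $\R$.

\subsection{The exponent $\kappa_4$}
The projection $\Pi_\lambda$ maps $f_1(x_1)e^{-|\bar x|^2/2}$ to $\langle f_1,h_k\rangle h_k(x_1)e^{-|\bar x|^2/2}$. Since $\|x_1h_k\|_2^2\le\lambda/2$, at least half of the $L^2$ mass of $h_k$ lies in $|x_1|\le\sqrt\lambda$. By H\"older's inequality,
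\[
\|\Pi_\lambda\|_{p\to q}\gtrsim\|h_k\|_{p'}\|h_k\|_q\gtrsim\lambda^{-\delta/2}.
\]

\subsection{The exponents $\kappa_1$ and $\kappa_3$}
Let $\ell\in\{0,1\}$ have the parity of $k$, and fix a spherical harmonic $Y$ of degree $\ell$. On functions of the form $F(r)Y(\omega)$, the operator $\Pi_\lambda$ is the projection onto the single function
\[
\varphi=r^{1-\frac d2}\mathcal L_{(k-\ell)/2}^{\ell+d/2-1}(r^2)Y(\omega),\qquad\|\varphi\|_2\sim1.
\]
Hence $\|\Pi_\lambda\|_{p\to q}\gtrsim\|\varphi\|_{1/a}\|\varphi\|_{1/b}$, for all $1\le p,q\le\infty$.

By Erd\'elyi's asymptotics (see \cite{Mu}), for $\lambda^{-1/2}\le r\le\sqrt\lambda/2$ the Laguerre factor equals
\[
(2/\pi)^{\frac12}r^{-\frac12}(\lambda-r^2)^{-\frac14}\big(\cos\Theta(r)+O(\lambda^{-\frac12}r^{-1})\big),\qquad\Theta'(r)=\sqrt{\lambda-r^2}.
\]
So the $L^{1/b}$ norm of $\varphi$ on $\{\varrho\le r\le2\varrho\}$ is at least $c\lambda^{-1/4}\varrho^{db-(d-1)/2}$ for $C\lambda^{-1/2}\le\varrho\le\sqrt\lambda/4$. The same holds with $a$ in place of $b$.

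For $a$ we use the smallest $\varrho$. For $b$ we use the smallest, the largest, or all dyadic $\varrho$. This gives
\begin{equation}\label{lowrad}
\|\Pi_\lambda\|_{p\to q}\gtrsim
\begin{cases}
\max(\lambda^{\frac d2\delta-1},\lambda^{\frac d2(b-a)-\frac12})&\text{for all }p,q,\\
\lambda^{\frac d2\delta-1}(\log\lambda)^b&\text{if }b=\frac{d-1}{2d}.
\end{cases}
\end{equation}

\subsection{The exponents $0$ and $\kappa_2$}
We return to the rescaled operator $\cP$. Let $f=f_1(x_1)e^{-|\bar x|^2}$, where $f_1$ is the indicator function of $[R^2,R^2+1]$, and put $u=\cP f$. Then $\|f\|_p\sim1$, and $V\le0$ on $\supp f$. We claim that
\begin{equation}\label{upper}
\|\chi_Tu\|_2\ls T^{\frac12}\quad(T\ge1),\qquad\|\chi_Tu\|_1\ls T^{\frac d2+1}\quad(T\ge4).
\end{equation}
The first bound follows from \eqref{kt}. For the second, note that $|x-y|\ge T^2/2$ if $x\in\supp\chi_T$ and $V(y)\le0$. Decompose the bump in \eqref{scaling} into $\rho$-pieces, over all dyadic $\rho>0$. By Lemma \ref{easy}(i), everything but the near pairs with $\rho\sim T$ contributes $O(1)$. For those we use Lemma \ref{Lq} with $\tau=s=1$ and $b=1$.

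Next we bound $u$ from below. Write $H=H_1+\bar H$, where $\bar H=-\Delta_{\bar x}+R^{-2}|\bar x|^2$. Expand $e^{-|\bar x|^2}=\sum_Eg_E$ with $\bar Hg_E=Eg_E$. Since $\sum_EE\|g_E\|_2^2\ls1$, we have $\sum_{E\le C}\|g_E\|_2^2\gtrsim1$ for some $C$.

For such $E$, the number $-E$ is an eigenvalue of $H_1$. The normalized eigenfunction is $\varphi_E(x_1)=R^{-1/4}h_n(R^{-1/2}x_1)$, where $2n+1=\lambda-RE$. Its turning point lies in $[R^2-C,R^2]$. We use two classical asymptotic formulas (\cite[Theorem 8.22.9]{Sz} and \cite{Mu}).

First, within distance $O(n^{-1/6})$ to the right of the turning point, the Airy approximation gives $h_n\sim n^{-1/12}$. Hence $\langle f_1,\varphi_E\rangle\gtrsim R^{-1/2}$.

Second, put $G=R^2-R^{-2}x_1^2-E$. Where $x_1\ge0$ and $G\gg1$,
\[
\varphi_E=(2/\pi)^{\frac12}R^{-\frac12}G^{-\frac14}\big(\cos\Theta+O(G^{-\frac32})\big),\qquad\Theta'=\sqrt G .
\]
Hence $\int_{x_1\ge R^2-T^2}\varphi_E^2\gtrsim T/R$ for $1\ll T\le R$.

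We have $u=2\pi R\sum_E\langle f_1,\varphi_E\rangle\varphi_E(x_1)g_E(\bar x)$, the sum being over all $E$ for which $-E$ is an eigenvalue of $H_1$. Also $V\le2T^2$ on $\{x_1\ge R^2-T^2\}$. Orthogonality in $\bar x$ therefore gives
\[
\|\chi_{\le T}u\|_2^2\gtrsim T,\qquad1\ll T\le R .
\]

Let $\Omega_T$ be the union of the sets $\{\chi_\tau=1\}$ with $\epsilon T\le\tau\le T$, where $\epsilon$ is a small constant. By \eqref{upper}, $\|u\|_{L^2(\Omega_T)}\gtrsim T^{1/2}$ and $\|u\|_{L^1(\Omega_T)}\ls T^{d/2+1}$ for large $T$. These exponents are the values of $\kappa_2$ at $b=\frac12$ and $b=1$. So H\"older's inequality yields
\[
\|u\|_{L^{1/b}(\Omega_T)}\gtrsim T^{\kappa_2},\qquad0\le b\le\tfrac12,\quad1\ll T\le R .
\]
Taking $T\sim1$ and $T\sim R$, we obtain $\|\cP\|_X\gtrsim\max(1,R^{\kappa_2})$. If $b=\frac d{2(d+1)}$, then $\kappa_2=0$, and summing over about $\log R$ disjoint sets $\Omega_T$ gives $\|\cP\|_X\gtrsim(\log R)^b$. By \eqref{scaling}, this completes the proof of Theorem \ref{main}. \qed

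\end{document}
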